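\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ep}{\varepsilon}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Dense non-uniqueness on almost every torus]{Dense non-uniqueness in $L^2$ for the cubic nonlinear Schr\"odinger equation on almost every torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The defocusing cubic nonlinear Schr\"odinger equation on a flat two-dimensional torus is locally well-posed in $H^s$ for all $s>0$. We show that on almost every flat torus its solution map has no continuous extension to any nonempty open subset of the critical space $L^2$, however short the time interval. In fact, each datum in a dense subset of $L^2$ is the initial value of a continuum of strong limits of smooth solutions.
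\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec.intro}

We study the initial value problem
\begin{equation}\label{NLS}
\begin{cases}
i\partial_tu+\Delta u=|u|^2u, & x\in\T^2_\Gamma,\ t\in\mathbb R,\\
u(0)=u_0\in L^2(\T^2_\Gamma).
\end{cases}
\end{equation}
Here $\Gamma$ is a lattice in $\mathbb R^2=\C$, and $\T^2_\Gamma$ is the flat torus whose characters are $e^{ik\cdot x}$, $k\in\Gamma$, with its measure normalized to one. The space $L^2$ is critical for scaling, and the $L^2$ norm is conserved.

On $\mathbb R^2$ and on $\mathbb R\times\T$ the problem is well-posed for small $L^2$ data \cite{CW,TT}. On the square torus Bourgain \cite{B93} proved local well-posedness in $H^s$ for $s>0$, and the estimates of Bourgain and Demeter \cite{BD} extend this to irrational tori. Herr and Kwak \cite{HK24,HK26} proved global well-posedness on the square torus in the same range. The case $s=0$ is left open by these works, because the $L^4$ Strichartz estimate on the square torus has a logarithmic loss \cite{TT,HK24}; for other tori see \cite{LSW,WX}. Kishimoto \cite{K} showed that, on the square torus and on most irrational rectangular tori, a solution map on $L^2$ cannot be smooth. Herr and Kwak \cite{HK26} showed that on the square torus it cannot be uniformly continuous. Both statements are compatible with the existence of a continuous flow on $L^2$.

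One might hope to find such a flow on a typical irrational torus, where the equation is in several respects better behaved. Deng, Germain and Guth \cite{DGG} proved that Strichartz estimates hold there on longer time intervals. Staffilani and Wilson \cite{SW} showed that on an irrational rectangular torus the only nontrivial exact resonances are rectangles parallel to the axes. We prove that the flow nevertheless does not exist, even locally near a given datum.

Call $\Gamma$ \emph{approximable} if there are an integer $D\ge1$ and vectors $v_l,v_l'\in\Gamma$ with
\begin{equation}\label{approx}
|v_l|\to\infty,\qquad |v_l|\,|v'_l-i\sqrt D\,v_l|\to0 .
\end{equation}
Almost every lattice is approximable, and so are almost every rectangular lattice and every rational lattice; see Appendix \ref{app}. By a \emph{limit solution} we mean a limit in $C([0,1];L^2)$ of smooth solutions of the equation in \eqref{NLS}. Limit solutions conserve the $L^2$ norm.

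\begin{theorem}\label{main}
Let $\Gamma$ be approximable. There is a dense set of data $u_0\in L^2(\T^2_\Gamma)$ with the following property. For every $T\in(0,1]$ there are a time $t\in(0,T]$ and a continuum of limit solutions $u$ with $u(0)=u_0$ whose means $\int u(t,x)\,dx$ are pairwise distinct.

In particular, for no $T>0$ and no nonempty open set $\mathcal U\subset L^2$ does the solution map on smooth data extend to a continuous map from $\mathcal U$ to $C([0,T];\mathcal D'(\T^2_\Gamma))$.
\end{theorem}

\begin{remark}
The examples of \cite{K,HK26} use sequences of data with no convergent subsequence, whereas in Theorem \ref{main} the data converge strongly. For the cubic equation on the circle, discontinuity of the solution map \cite{CCT} and non-uniqueness of generalized solutions \cite{C} are known in negative Sobolev spaces.

We do not treat the null set of lattices that are not approximable. If the $L^4$ estimate held without loss on one of them, the contraction argument would give well-posedness there for small $L^2$ data. We do not know whether this happens.
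\end{remark}

To prove Theorem \ref{main} we attach to a given smooth datum an infinite chain of switches, of summable norm and increasing frequency. Each switch interacts with what precedes it only through the zero Fourier mode, on which it exerts a force close to $\alpha t^2$ or to $-\alpha t^2$. The sign is decided by the much smaller force of the next switch. Thus a choice made at infinite frequency reaches the low modes at once. This is the scenario of Lorenz \cite{L}; a different realization of it, for the Navier--Stokes equations, is due to Coiculescu and Palasek \cite{CP}. A switch is built from two kinds of resonant rectangles. The oblique ones produce a logarithm, which gives a wide Gaussian packet an arbitrarily strong self-interaction. The axis parallel ones couple such a packet to a single mode, with a strength independent of its width.

Section \ref{sec.primer} describes the switch in a scalar model, and introduces a forced equation and a $3\times3$ matrix system. Section \ref{sec.res} contains the facts about resonances that we need. In Section \ref{sec.real} we realize the matrix system inside \eqref{NLS}, and in Section \ref{sec.dyn} we show that it acts as a switch. Theorem \ref{main} is proved in Section \ref{sec.proof}.

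Several of our tools come from earlier work. Diophantine approximation was used to carry resonances over to irrational tori in \cite{K} and by Giuliani and Guardia \cite{GG}. The role of Gaussians and of weighted supremum norms comes from Faou, Germain and Hani \cite{FGH}, and averaging in the Wiener algebra from Carles, Dumas and Sparber \cite{CDS}. The weak limit argument in Lemma \ref{locking} is in the spirit of Bornemann \cite{Bo}. We prove the versions that we use.

\section{Primer on the Switch}\label{sec.primer}

The following model serves only as orientation. Consider
\[
\ddot y=\frac{y}{\sqrt{\kappa^2+y^2}}+g(t),\qquad |g|\le\tfrac12,\qquad 0<\kappa\ll1,
\]
a particle on a hill with a nearly singular top, as in Norton's dome \cite{N}. Whatever $g$ is, some initial position keeps the particle in $|y|\le\kappa$. If one now adds $\pm\beta t^3$ to $g$, with $\beta>0$ tiny but fixed, the particle leaves at a time that tends to $0$ with $\kappa$. From then on the hill exerts a force close to $\pm1$. The gain can therefore be made as large as we wish.

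\subsection{The forced equation}
Let $\mathcal B$ be the closed unit ball of $L^\infty([0,1];\C)$. With the weak-$*$ topology it is compact and metrizable. For smooth $w$ and $F\in\mathcal B$ consider
\begin{equation}\label{forced}
i\partial_tu+\Delta u=\big(|u|^2-2\|u\|_{L^2}^2\big)u+F(t),\qquad u(0)=w .
\end{equation}
We write $U(w,F)$ for the solution, and $z(w,F)(t)$ for its mean at time $t$. The solution of \eqref{NLS} with datum $w$ is $e^{-2it\|w\|_{L^2}^2}U(w,0)$.

\begin{lemma}\label{basic}
The solutions $U(w,F)$, $F\in\mathcal B$, exist on $[0,1]$, are uniformly bounded in $H^2$, and have $L^2$ norm at most $\|w\|_{L^2}+1$. If $G(t)=\int_0^t(F-F')$, then
\begin{equation}\label{lip}
\|U(w,F)(t)-U(w,F')(t)+iG(t)\|_{H^2}\le K(w)\int_0^t|G| .
\end{equation}
In particular $F\mapsto U(w,F)$ is continuous from $\mathcal B$ to $C([0,1];H^2)$.
\end{lemma}

\begin{proof}
Local existence holds because $H^2$ is an algebra, and $\frac d{dt}\|u\|_{L^2}\le|F|$. A time dependent phase removes the term $2\|u\|_{L^2}^2u$ without changing $|F|$. Since $F$ is constant in space, $E=\int|\nabla u|^2+\frac12|u|^4$ satisfies $\dot E\le2\|u\|_{L^3}^3\le CE^{3/4}$, so $u$ is bounded in $H^1$. On bounded sets of $H^1$ one has $\|u\|_{L^\infty}^2\le C\log(2+\|u\|_{H^2})$, by \cite{BG}. Together with $\||u|^2u\|_{H^2}\le C\|u\|_{L^\infty}^2\|u\|_{H^2}$, this gives the $H^2$ bound. Finally, the function on the left of \eqref{lip} vanishes at $t=0$, and $i\partial_t+\Delta$ maps it to the difference of the two nonlinear terms. Gronwall's inequality gives \eqref{lip}.
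\end{proof}

The signals passed along the chain belong to the weak-$*$ compact sets
\[
\F(\alpha)=\big\{F:\ |F(t)-\alpha t^2|\le\tfrac14|\alpha|t^2\ \text{a.e. on }[0,1]\big\},\qquad \alpha\in\C,\quad 0<|\alpha|\le\tfrac14 .
\]
Distances between forces are always measured in $L^\infty$.

\subsection{The matrix system}
For a complex matrix $A=(A_{rj})_{0\le r,j\le2}$ put
\[
B(A)_{rj}=2\sum_{r',j'}A_{rj'}\bar A_{r'j'}A_{r'j},
\]
where $r'=0$ is omitted if $r=0$, and $j'=0$ is omitted if $j=0$. Given $\lambda>0$, let $\lambda_{11}=\lambda_{12}=1$ and $\lambda_{21}=\lambda_{22}=\lambda$, and let all other $\lambda_{rj}$ be zero. The \emph{matrix system} is
\begin{equation}\label{matrix}
\begin{gathered}
i\dot A_{rj}=B(A)_{rj}+\lambda_{rj}|A_{rj}|^2A_{rj}\qquad((r,j)\ne(0,0)),\\
A_{00}=z(w,F+\Phi),\qquad \Phi=B(A)_{00}.
\end{gathered}
\end{equation}
We regard $F$ as its input and $\Phi$ as its output. Let $A'\in\C^8$ denote the entries other than $A_{00}$. We always assume
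\begin{equation}\label{small}
|A'(0)|\le2\ep,\qquad 0<\ep\le\tfrac18,\qquad \|F\|_{L^\infty}\le\tfrac12 .
\end{equation}
For $r\neq0$ the sum $\sum_j\bar A_{rj}B(A)_{rj}$ is real, as one sees by exchanging $j$ and $j'$. So the norms of rows $1$ and $2$ are conserved, and likewise those of columns $1$ and $2$. Hence
\begin{equation}\label{apriori}
|A'(t)|\le3\ep,\qquad |\Phi(t)|\le2|A'(t)|^3\le\ep .
\end{equation}
With Lemma \ref{basic}, this shows that \eqref{matrix} has a unique solution on $[0,1]$.

\section{Resonances}\label{sec.res}

From now on $\Gamma$ and $D$ satisfy \eqref{approx}, and all constants may depend on them. Let $\mathcal O$ be the ring $\Z+i\sqrt D\,\Z$.

The frequencies of a switch are indexed by the group $\Lambda=\Z^2\times\Z^2$. A point $m=(\sx,\sy)\in\Lambda$ has \emph{row} $\sx=(p_1,n_1)$, \emph{column} $\sy=(p_2,n_2)$, \emph{block} $(p_1,p_2)$ and \emph{position} $n(m)=n_1+i\sqrt D\,n_2\in\mathcal O$. Let $\Sigma$ be the disjoint union of $\Gamma$ and $\Lambda$ with the two origins identified.

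A triple $(m_1,m_2,m_3)\in\Sigma^3$ is \emph{degenerate} if $m_2\in\{m_1,m_3\}$. A nondegenerate triple in $\Lambda$ is \emph{parallel} if one of $m_1,m_3$ lies in the row of $m_2$ and the other in its column. It is \emph{oblique} if its points lie in one block, and the vectors $n(m_1)-n(m_2)$ and $n(m_3)-n(m_2)$ are orthogonal and not on the coordinate axes.

\begin{lemma}\label{embed}
There are maps $\pi_\ell:\Sigma\to\Gamma$, equal to the identity on $\Gamma$ and additive on $\Lambda$, with the following properties. Any two distinct points have distinct images for large $\ell$. For each nondegenerate triple not contained in $\Gamma$, the number
\[
\Omega_\ell=2(\pi_\ell m_1-\pi_\ell m_2)\cdot(\pi_\ell m_3-\pi_\ell m_2)
\]
tends to $0$ if the triple is parallel or oblique, and $|\Omega_\ell|\to\infty$ otherwise.
\end{lemma}

\begin{proof}
By a diagonal argument it suffices to treat the points of a fixed finite set $S\subset\Sigma$ containing $0$. For an integer $L$ define $\nu_L:\Lambda\to\mathcal O$ by
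\[
\nu_L(m)=(L^3p_1+n_1)+i\sqrt D\,(Lp_2+n_2).
\]
For a nondegenerate triple in $\Lambda$ we have $\nu_L(m_1-m_2)\cdot\nu_L(m_3-m_2)=XX'+DYY'$, where $(X,Y)$ and $(X',Y')$ are nonzero pairs of polynomials in $L$. Suppose that this polynomial is zero. If $XX'=YY'=0$, the triple is parallel. Otherwise $\deg XX'\in\{0,3,6\}$ equals $\deg YY'\in\{0,1,2\}$, so all four factors are nonzero constants and the triple is oblique. We may thus fix $L$ so that $\nu_L$ is injective on $S\cap\Lambda$, and so that among the nondegenerate triples of $S\cap\Lambda$ the inner product vanishes exactly for the parallel and oblique ones.

Choose $\theta$ on the unit circle with $\Re(\theta\xi)\ne0$ for all nonzero $\xi$ in the countable group generated by the products $\nu\bar k$, $\nu\in\mathcal O$, $k\in\Gamma$. We claim that there are additive maps $\iota_j:\mathcal O\to\Gamma$ and numbers $\rho_j\in\C$ with
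\[
|\rho_j|\to\infty,\qquad \rho_j/|\rho_j|\to\theta,\qquad |\rho_j|\,|\iota_j(\nu)-\rho_j\nu|\to0\quad(\nu\in\mathcal O).
\]
Indeed, we may assume $v_l/|v_l|\to\theta_0$. Choose nonzero $\zeta_j\in\mathcal O$ whose directions tend to $\theta/\theta_0$. Let $\iota_j$ be multiplication by $\zeta_j$ followed by $n_1+i\sqrt D\,n_2\mapsto n_1v_l+n_2v_l'$, and let $\rho_j=\zeta_jv_l$. By \eqref{approx} this works if $l=l(j)$ is large enough.

Define $\pi_j=\iota_j\circ\nu_L$ on $\Lambda$. It is injective on $S$ for large $j$. Label a point of $\Gamma$ by $(k,0)$ and a point of $\Lambda$ by $(0,\nu_L(m))$. Let $(k,\nu)$ be the difference of the labels of $m_1$ and $m_2$, and $(k',\nu')$ that of $m_3$ and $m_2$. Then
\[
\tfrac12\Omega_j=|\rho_j|^2\,\nu\cdot\nu'+\Re\big(\rho_j(\nu\bar k'+\nu'\bar k)\big)+k\cdot k'+o(1).
\]
This settles the triples in $\Lambda$. It also shows that $|\Omega_j|\to\infty$ unless
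\begin{equation}\label{both}
\nu\cdot\nu'=0\quad\text{and}\quad\nu\bar k'+\nu'\bar k=0 .
\end{equation}
It remains to exclude \eqref{both} for a nondegenerate triple meeting both $\Gamma\setminus\{0\}$ and $\Lambda\setminus\{0\}$. Up to exchanging $m_1$ and $m_3$ there are four cases.
\begin{itemize}
\item $m_2,m_3\in\Gamma$ and $m_1\notin\Gamma$. Then $\nu'=0$ and $\nu\bar k'\ne0$.
\item $m_2\in\Gamma\setminus\{0\}$ and $m_1,m_3\notin\Gamma$. Then $k=k'\neq0$, so \eqref{both} forces $\nu'=-\nu$ and then $\nu=0$, which is false.
\item $m_2\notin\Gamma$ and $m_1,m_3\in\Gamma$. Then $\nu=\nu'\ne0$.
\item $m_2,m_3\notin\Gamma$ and $m_1\in\Gamma\setminus\{0\}$. Then $k'=0$ and $\nu'\bar k\ne0$.\qedhere
\end{itemize}
\end{proof}

We turn to the oblique triples of one block. For $\phi:\mathcal O\to\C$ let
\[
\mathcal T\phi(n)=\sum_{\nu\perp\nu'}\phi(n+\nu)\,\bar\phi(n+\nu+\nu')\,\phi(n+\nu'),
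\]
where $\nu,\nu'\in\mathcal O$ are not on the axes. For large $N$ set
\[
\varpi(n)=(1+|n|/N)^{-3},\qquad \mathsf g(n)=e^{-|n|^2/(2N^2)},\qquad \phi_N=\mathsf g/\|\mathsf g\|_{\ell^2}.
\]

\begin{lemma}\label{gauss}
We have $\mathcal T\varpi\le CN^2(\log N)\varpi$. Moreover, there is a number $L_N\asymp\log N$ such that $|\mathcal T\phi_N-L_N\phi_N|\le CN^{-1}\varpi$.
\end{lemma}

\begin{proof}
Write $\nu=s\xi$ and $\nu'=t\xi^\perp$ with $s,t\in\Z\setminus\{0\}$. Here $\xi$ runs, up to sign, over the primitive vectors of $\mathcal O$ off the axes, and $\xi^\perp$ is a primitive vector orthogonal to $\xi$. Since $i\sqrt D\,\xi$ is a multiple of $\xi^\perp$ and vice versa, $|\xi^\perp|\asymp|\xi|$. Orthogonality gives
\begin{equation}\label{pyth}
|n+\nu|^2+|n+\nu'|^2=|n|^2+|n+\nu+\nu'|^2 .
\end{equation}

For the first claim, \eqref{pyth} and symmetry let us assume $|n+\nu|\ge|n|/2$. One of $n+\nu'$ and $n+\nu+\nu'$ has modulus at least $|\nu|/2$. So the summand is at most
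\[
C\varpi(n)\varpi(\nu)\big(\varpi(n+\nu')+\varpi(n+\nu+\nu')\big).
\]
The sum of the last factor over $t$ is $O(1+N/|\xi|)$. Therefore
\[
\mathcal T\varpi\le C\varpi\Big(\sum_{|\xi|\le N}\frac{N^2}{|\xi|^2}+\sum_{\nu\in\mathcal O}\varpi(\nu)\Big)\le CN^2(\log N)\varpi .
\]

For the second claim, \eqref{pyth} gives
\[
\mathcal T\mathsf g(n)=\mathsf g(n)\sum_\xi\sum_{s,t\ne0}\mathsf g(n+s\xi+t\xi^\perp)^2 .
\]
The inner sum is a product of two one-dimensional Gaussian sums. For $|\xi|\le N$, comparison with integrals shows that it equals $\pi N^2/(|\xi||\xi^\perp|)+O(N/|\xi|)$, uniformly in $n$. These errors add up to $O(N^2)$. For $|\xi|>N$, the inequality $|n+n'|^2\ge\frac15|n'|^2-\frac14|n|^2$ bounds the inner sum by $Ce^{|n|^2/(4N^2)}e^{-|\xi|^2/(5N^2)}$. Hence
\[
\mathcal T\mathsf g=\pi N^2\Big(\sum_{|\xi|\le N}\frac1{|\xi||\xi^\perp|}\Big)\mathsf g+O\big(N^2e^{-|n|^2/(4N^2)}\big).
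\]
The sum in parentheses is comparable to $\log N$, because primitive vectors have positive density. Since $\|\mathsf g\|_{\ell^2}\asymp N$, the claim follows.
\end{proof}

\section{Realizing the Matrix System}\label{sec.real}

\begin{proposition}\label{realize}
Let $w$ be a trigonometric polynomial, $0<\ep\le\frac18$, and $\lambda,\delta>0$. There is a linear map $\mathcal E$ from $\C^8$ to trigonometric polynomials with the following property. For all $A'(0)$ and $F$ as in \eqref{small}, the output $\Phi$ of \eqref{matrix} and the datum $w'=w+\mathcal EA'(0)$ satisfy, on $[0,1]$,
\begin{align}
|z(w',F)-z(w,F+\Phi)|&\le\delta,\label{mean}\\
\|U(w',F)-U(w,F+\Phi)\|_{L^2}&\le4\ep.\label{ltwo}
\end{align}
\end{proposition}

\begin{proof}
The constants $K$ in this proof may depend on $w$ and $\lambda$, but not on $N$, $A'(0)$ or $F$.

\emph{Step 1: a system on $\Lambda$.} Let $J_1=\lceil L_N\rceil$ and $J_2=\lceil L_N/\lambda\rceil$. Choose disjoint sets $P_1,P_2$ of positive integers with $|P_r|=J_r$. Put
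\[
X_0=Y_0=\{0\}\subset\Z^2,\qquad X_r=P_r\times\Z,\qquad Y_j=\{j\}\times\Z\qquad(r,j=1,2),
\]
and $X=\bigcup X_r$, $Y=\bigcup Y_j$. If a parallel or oblique triple lies in $X\times Y$, so does $m_1-m_2+m_3$. Oblique triples occur only in $X_r\times Y_j$ with $r,j\ne0$.

For $V:X\times Y\to\C$, let $\mathcal R(V)_m$ be the sum of $V_{m_1}\bar V_{m_2}V_{m_3}$ over the parallel and oblique triples with $m_1-m_2+m_3=m$. The oblique part acts on each full block by $\mathcal T$, and the parallel part is
\begin{equation}\label{par}
2\sum_{\sx'\ne\sx,\ \sy'\ne\sy}V_{\sx\sy'}\bar V_{\sx'\sy'}V_{\sx'\sy}.
\end{equation}
Consider the system
\begin{equation}\label{block}
i\dot V_m=\mathcal R(V)_m-|V_m|^2V_m\quad(m\ne0),\qquad V_0=z\big(w,F+\mathcal R(V)_0\big).
\end{equation}

Set $\rho_\sx=(J_rN)^{-1/2}$ on $X_r$ and $\rho'_\sy=N^{-1/2}$ on $Y_j$ for $r,j\neq0$, and $\rho_0=\rho'_0=1$. Define
\[
W_m=\rho_\sx\rho'_\sy\,\varpi(n(m)),\qquad \|V\|_*=\sup_m|V_m|/W_m .
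\]
Then $\sum_m(\rho_\sx\rho_\sy')^2\varpi(n(m))\le C$, so $\|V\|_{\ell^2}\le C\|V\|_*$. Also
\[
\varpi(n(\sx,\sy'))\,\varpi(n(\sx',\sy))\le C\varpi(n(\sx,\sy)).
\]
Hence the trilinear map \eqref{par} has norm at most $C$ for $\|\cdot\|_*$. By Lemma \ref{gauss} the oblique part has norm at most $C\max_r(\log N)/J_r\le K$. The term $|V_m|^2V_m$, $m\ne0$, has norm at most $1/N$. So the nonlinearity in \eqref{block} is locally Lipschitz for $\|\cdot\|_*$, uniformly in $N$.

\emph{Step 2: Gaussian packets.} Let $f_0=g_0=\mathbf 1_{\{0\}}$. For $r,j\ne0$, let $f_r$ and $g_j$ be the $\ell^2$-normalized positive multiples of $e^{-n_1^2/(2N^2)}\mathbf 1_{X_r}$ and $e^{-Dn_2^2/(2N^2)}\mathbf 1_{Y_j}$. To a matrix $A$ associate
\[
V^A_{\sx\sy}=\sum_{r,j}A_{rj}f_r(\sx)g_j(\sy),\qquad \|V^A\|_*\le C|A| .
\]
On $X_r\times Y_j$, the expression \eqref{par} for $V^A$ equals
\[
2f_r(\sx)g_j(\sy)\sum_{r',j'}A_{rj'}\bar A_{r'j'}A_{r'j}\big(1-f_{r'}(\sx)^2\big)\big(1-g_{j'}(\sy)^2\big).
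\]
This is $V^{B(A)}$ up to $O(|A|^3/N)$ in $\|\cdot\|_*$. On each block of $X_r\times Y_j$ with $r,j\ne0$ we have $V^A=A_{rj}J_r^{-1/2}\phi_N$. By Lemma \ref{gauss} the oblique part there is
\[
\frac{L_N}{J_r}|A_{rj}|^2V^A+O\big(|A|^3W/J_r\big),\qquad\text{where }\ \Big|\frac{L_N}{J_r}-\lambda_{rj}\Big|\le\frac K{\log N}.
\]
So if $A$ solves \eqref{matrix}, then $V^A$ solves the differential equations in \eqref{block} up to an error of norm $K/\log N$, and $\mathcal R(V^A)_0=\Phi$ exactly.

Let $V$ solve \eqref{block} with $V(0)=V^{A(0)}$. We use \eqref{lip} for the component $m=0$. As long as $\|V-V^A\|_*$ is below a small constant, so that the force stays in $\mathcal B$, we get
\[
\|V(t)-V^{A(t)}\|_*\le K\int_0^t\|V-V^A\|_*+\frac K{\log N}.
\]
Hence, for large $N$, the solution $V$ exists on $[0,1]$, and $\tilde u=U(w,F+\mathcal R(V)_0)$ satisfies
\[
\|V-V^A\|_*+\|\tilde u-U(w,F+\Phi)\|_{H^2}\le K/\log N .
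\]
The $\ell^2$ norm of $V^A$ away from $0$ is $|A'|\le3\ep$. We now fix $N$ so large that
\begin{equation}\label{fixN}
\|\tilde u-U(w,F+\Phi)\|_{L^2}\le\tfrac13\min(\delta,\ep),\qquad \|V\|_{\ell^2(X\times Y\setminus\{0\})}\le\tfrac{10}3\ep .
\end{equation}

\emph{Step 3: return to the torus.} Let $\mathbf e_k$ be the standard basis of $\ell^1(\Gamma)$. In the variables $\psi_k=e^{it|k|^2}\hat u(k)$, equation \eqref{forced} reads $i\dot\psi=\mathcal N_t(\psi)+F\mathbf e_0$, where
\[
\mathcal N_t(\psi)=\sum_{k_1,k_2,k_3}e^{2it(k_1-k_2)\cdot(k_3-k_2)}\psi_{k_1}\bar\psi_{k_2}\psi_{k_3}\mathbf e_{k_1-k_2+k_3}-2\|\psi\|_{\ell^2}^2\psi .
\]
This map is locally Lipschitz on $\ell^1(\Gamma)$, uniformly in $t$. Extend $V$ to $\Sigma$ by $V_k=e^{it|k|^2}\widehat{\tilde u}(k)$ on $\Gamma$ and by zero on the rest of $\Lambda$, and put $\psi^\ell=\sum_mV_m\mathbf e_{\pi_\ell m}$.

Expand $\mathcal N_t(\psi^\ell)$ as a sum over $\Sigma^3$. The degenerate triples contribute $2\|V\|_{\ell^2}^2\psi^\ell-\sum_m|V_m|^2V_m\mathbf e_{\pi_\ell m}$. Using \eqref{block} and the equation for $\tilde u$, we find
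\begin{multline}\label{resid}
\mathcal N_t(\psi^\ell)+F\mathbf e_0-i\dot\psi^\ell=2\big(\|V\|_{\ell^2}^2-\|\psi^\ell\|_{\ell^2}^2\big)\psi^\ell\\
+\sum\big(e^{it\Omega_\ell}-\chi\big)V_{m_1}\bar V_{m_2}V_{m_3}\,\mathbf e_{\pi_\ell m_1-\pi_\ell m_2+\pi_\ell m_3}.
\end{multline}
The sum is over the nondegenerate triples not contained in $\Gamma$, and $\chi$ is $1$ for parallel and oblique triples and $0$ for the others.

The weight $W$ is summable and $\tilde u$ is bounded in $H^2$. So the $\ell^1$ tails of $V(t)$ are small, uniformly in $t$, $A'(0)$ and $F$. Each $V_m$ is Lipschitz in $t$ with the same uniformity. By Lemma \ref{embed}, $\pi_\ell$ is eventually injective on any finite set, so the first term on the right of \eqref{resid} tends to $0$. By the same lemma, the integral over $[0,t]$ of each term of the sum tends to $0$; when $\chi=0$ we integrate by parts once. Hence the integral of \eqref{resid} over $[0,t]$ tends to $0$ in $\ell^1$, uniformly in $t$, $A'(0)$ and $F$.

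Define
\[
\mathcal E_\ell A'=\sum_{m\in X\times Y\setminus\{0\},\ |n(m)|\le\ell}V^A_m\,e^{i\pi_\ell m\cdot x}.
\]
The Fourier coefficients of $w+\mathcal E_\ell A'(0)$ differ from $\psi^\ell(0)$ by $o(1)$ in $\ell^1$. By Gronwall's inequality, the solution $\psi$ with this datum and force $F$ satisfies $\|\psi-\psi^\ell\|_{\ell^1}\to0$ uniformly. Moreover $\psi^\ell_0\to V_0$, and the $\ell^2$ norm of the part of $\psi^\ell$ coming from $\Lambda\setminus\{0\}$ tends to $\|V\|_{\ell^2(\Lambda\setminus\{0\})}$, again uniformly. In view of \eqref{fixN}, $\mathcal E=\mathcal E_\ell$ works for large $\ell$.
\end{proof}

\section{Dynamics}\label{sec.dyn}

The aim of this section is the following statement.

\begin{proposition}\label{switch}
For each $R$ there is $\ep_0(R)\in(0,\frac18]$ with the following property. Let $w$ be smooth with $\|w\|_{L^2}+1\le R$, let $0<\ep\le\ep_0(R)$, and let $|\alpha|=\ep^9$. Let $\beta$ be a positive multiple of $-i\alpha$ with $|\beta|\le\frac14$, and let $\delta>0$. Then there are $\lambda>0$, a continuous path of initial data $A'_p$, $p\in[-1,1]$, with $|A'_p|\le2\ep$, and $p_0\in[-1,1]$, such that the output $\Phi$ of \eqref{matrix} is within $\delta$ of $\F(\pm\alpha)$ in each of the cases
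\[
\text{\rm(i)}\ \ p=p_0,\ F\in\F(\pm\beta);\qquad\qquad\text{\rm(ii)}\ \ p=\pm1,\ F=0 .
\]
\end{proposition}

Put $h=\ep^2$, write $\alpha=i\ep^9c_0$ with $|c_0|=1$, and write
\[
A=\begin{pmatrix}z&\ep a_1&\ep a_2\\ \ep^3c&\ep b_1&\ep b_2\\ d&\ep\gamma_1&\ep\gamma_2\end{pmatrix}.
\]
Thus $\beta=|\beta|c_0$ and $|z|\le R$. For $a,b\in\C^2$ let $\ip ab=a_1\bar b_1+a_2\bar b_2$ and $\mathcal K(a)=(|a_1|^2a_1,|a_2|^2a_2)$. Then \eqref{matrix} becomes
\begin{equation}\label{full}
\begin{aligned}
i\dot a&=2h\big[(\ip ab+\ep z\bar c)b+\ip a\gamma\gamma\big]+O(|d|),\\
i\dot b&=2h\big[(\ip ba+\ep c\bar z)a+(|b|^2+h^2|c|^2)b+\ip b\gamma\gamma\big]+h\mathcal K(b)+O(|d|),\\
i\dot c&=2\ep^{-1}\ip baz+2h|b|^2c+O(|d|),\\
i\dot\gamma&=2h\big[\ip\gamma aa+\ip\gamma bb+|\gamma|^2\gamma\big]+\lambda h\mathcal K(\gamma)+O(|d|),\\
i\dot d&=2h\big[\ip\gamma az+\ep^3\ip\gamma bc+|\gamma|^2d\big],\\
\Phi&=2\ep^5\ip abc+O(|d|),
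\end{aligned}
\end{equation}
with implied constants independent of $\lambda$ and $F$. We use the quadratic quantities
\[
s_a=2\bar a_1a_2,\qquad Z_a=|a_1|^2-|a_2|^2,\qquad q=s_a+s_b .
\]
Direct computation gives three rules.
\begin{enumerate}
\item[(R1)] A term $2h\ip abb$ in $i\dot a$ contributes $2ih(Z_bs_a-Z_as_b)$ to $\dot s_a$, and $2h\Im(s_a\bar s_b)$ to $\dot Z_a$.
\item[(R2)] A term $h\mathcal K(a)$ in $i\dot a$ contributes $ihZ_as_a$ to $\dot s_a$, and nothing to $\dot Z_a$.
\item[(R3)] A term $\theta b$ in $i\dot a$, together with $\bar\theta a$ in $i\dot b$, changes neither $q$ nor $Z_a+Z_b$.
\end{enumerate}

For $0<\kappa\le h^2$ and $p\in[-1,1]$, let $q_0=\kappa(1+ip)$, and let $\zeta=\sqrt{1-q_0}$ be the root near $1$. The initial datum $A_p'$ is
\begin{equation}\label{data}
a=\frac{(\bar\zeta,-\zeta)}{\sqrt2},\qquad b=\frac{(1,1)}{\sqrt2},\qquad \gamma=\frac{(1,-q_0/|q_0|)}{\sqrt2},\qquad c=c_0,\qquad d=0 .
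\end{equation}
Then $|A'_p|\le2\ep$, and initially $q=q_0$, $s_\gamma=-q_0/|q_0|$ and $Z_a=Z_b=Z_\gamma=0$.

\subsection{The limit of strong self-interaction}
For $q\ne0$ let $e=q/|q|$, and let $M_e$ be the Hermitian map $M_ea=(a_1-\bar ea_2,\,a_2-ea_1)$. Write $\omega=\ip ab$. The \emph{reduced system}, defined as long as $q\neq0$, is
\begin{equation}\label{reduced}
\begin{aligned}
i\dot a&=h\big[2(\omega+\ep z\bar c)b+M_ea\big],\\
i\dot b&=h\big[2(\bar\omega+\ep c\bar z)a+2(|b|^2+h^2|c|^2)b+\mathcal K(b)+M_eb\big],\\
i\dot c&=2\ep^{-1}\bar\omega z+2h|b|^2c,\qquad z=z(w,F+\Phi),\qquad\Phi=2\ep^5\omega c,
\end{aligned}
\end{equation}
with the data \eqref{data}. By \eqref{lip}, its solutions are locally unique and depend continuously on $p$.

\begin{lemma}\label{locking}
Fix $w$, $\ep$, $c_0$, $\kappa$ and $p$. Let $\lambda_n\to\infty$ and $F_n\to F$ weak-$*$, with $\|F_n\|_{L^\infty}\le\frac12$. Suppose that \eqref{reduced} with input $F$ has a solution on $[0,1]$, with output $\Phi$. Then the outputs $\Phi_n$ of \eqref{matrix} converge uniformly to $\Phi$.
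\end{lemma}

\begin{proof}
By \eqref{apriori}, \eqref{full} and Lemma \ref{basic}, the functions $a,b,c,z,|\gamma_1|^2,|\gamma_2|^2$ are bounded and Lipschitz, uniformly in $n$. Work first on the largest interval $[0,t_*]$ on which $|\gamma_1|^2,|\gamma_2|^2\ge\frac14$. There
\[
\gamma_j=\frac{i\dot\gamma_j+O(1)}{\lambda h|\gamma_j|^2}.
\]
We insert this in Duhamel's formula for $d$ and integrate by parts, obtaining $d=O(1/\lambda)$. Conservation of the column norms gives $Z_a+Z_b=-Z_\gamma$. So (R1)--(R3) yield
\begin{align*}
\dot q&=ihZ_bs_b+O(|Z_\gamma|+\lambda^{-1}),\\
\dot s_\gamma&=i\lambda hZ_\gamma s_\gamma+O(|Z_\gamma|+\lambda^{-1}),\\
\dot Z_\gamma&=2h\Im(s_\gamma\bar q)+O(\lambda^{-1}).
\end{align*}
Consequently
\begin{equation}\label{energy}
\frac d{dt}\Big(\frac\lambda4Z_\gamma^2+\Re(s_\gamma\bar q)\Big)=\Re(s_\gamma\dot{\bar q})+O(|Z_\gamma|+\lambda^{-1}).
\end{equation}
Hence $Z_\gamma=O(\lambda^{-1/2})$. Since $h|\gamma|^2+|d|^2=h$, we get $|\gamma_j|^2\to\frac12$, and $t_*=1$ for large $n$.

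Along a subsequence, $a,b,c,z$ and $\dot q$ converge uniformly, and $s_\gamma\to\sigma$ weak-$*$ with $|\sigma|\le1$. We keep the same letters for the limits. The equation for $Z_\gamma$ gives $\Im(\sigma\bar q)=0$. So on any interval $[0,t']$ on which $q\neq0$ we have $\sigma=-\rho e$, with $\rho$ real and $|\rho|\le1$. Integrate \eqref{energy}, discard the term $\lambda Z_\gamma^2/4$ and pass to the limit. This gives, for almost every $t\le t'$,
\[
(1-\rho(t))\,|q(t)|\le\int_0^t(1-\rho)\,\frac{d|q|}{dt}.
\]
By Gronwall's inequality $\rho=1$. Now
\[
2\ip a\gamma\gamma=\big(2|\gamma_1|^2a_1+\bar s_\gamma a_2,\ s_\gamma a_1+2|\gamma_2|^2a_2\big)
\]
converges weak-$*$ to $M_ea$, and similarly for $b$. So the limit solves \eqref{reduced} until $q$ first vanishes. By uniqueness it agrees with the given solution, for which $q$ never vanishes. Since every subsequence has a further subsequence with this limit, the lemma follows.
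\end{proof}

\subsection{Escape}
We now study \eqref{reduced}. The constants $C$, and those in $O(\cdot)$, depend only on $R$, and $\ep_0(R)$ is small in terms of them. The constants $K$, and those in $O_K(\cdot)$, may also depend on $w,\ep,\beta$, but not on $\kappa$, $p$ or $F$.

Write $s=s_b$, $Z=Z_b$ and $\mu=a_1\bar b_1-a_2\bar b_2$. Note that $M_ea=2\ip a\gamma\gamma$ for a unit vector $\gamma$ with $Z_\gamma=0$ and $s_\gamma=-e$. So (R1)--(R3) show that $Z_a+Z_b$ remains zero, and that
\begin{equation}\label{dome}
\dot q=ihZs,\qquad \dot Z=2h(1-|q|)\Im(e\bar s)+4h\ep\Im(c\mu\bar z).
\end{equation}
Since $Z_a+Z_b=0$, we have the identity $|q|^2=(|a|^2-|b|^2)^2+4|\omega|^2$. The quantity $|a|^2+|b|^2$ is conserved. As long as $|c|\le2$, the total force lies in $\mathcal B$, and we obtain successively
\begin{equation}\label{rough}
\begin{gathered}
|\dot a|+|\dot b|\le Ch,\qquad |Z|+|s-1|\le Cht,\\
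2|\omega|\le|q|\le2\kappa+Ch^2t^2,\qquad |\mu-1|+|c-c_0|\le Ch.
\end{gathered}
\end{equation}
So these bounds hold as long as the solution exists. Next,
\[
i\dot\omega=h\big[2(\omega+\ep z\bar c)(|b|^2-|a|^2)-2(|b|^2+h^2|c|^2)\omega-\tfrac12|b|^2\omega-\tfrac12Z\mu\big].
\]
Together with \eqref{dome} and \eqref{rough}, this gives
\begin{equation}\label{lead}
\dot Z=2h\big(\Im e+O(\ep)\big),\qquad i\dot\omega=-\tfrac h2Z\mu+O(h|q|).
\end{equation}
Write $q=q_1+iq_2$ and $\tau=\Im s/\Re s$. Then $\dot q_2=hZ\Re s$ and $\dot q_1=-\tau\dot q_2$, while $\tau(0)=0$ and $|\dot\tau|\le Ch$. Thus
\begin{equation}\label{qone}
q_1=\kappa-\tau q_2+\int_0^t\dot\tau q_2,\qquad |q_1(t)-\kappa|\le Ch\sup_{[0,t]}|q_2| .
\end{equation}
In particular, $\frac12\kappa\le q_1\le\frac32\kappa$ as long as $|q_2|\le\kappa$, and the solution exists for at least that long.

\begin{lemma}\label{escape}
Suppose that $|q_2|$ reaches $\kappa$, for the first time at $t_1\in[0,1]$, and that $q_2(t_1)=\pm\kappa$. Then the solution exists on $[0,1]$, the function $\pm q_2$ is strictly increasing on $[t_1,1]$, and $\Phi$ is within $K(t_1+\sqrt\kappa)$ of $\F(\pm\alpha)$.
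\end{lemma}

\begin{proof}
We treat the upper sign; the other is the same. We have $Z(t_1)\ge0$, also when $t_1=0$. As long as $q_2$ is nondecreasing after $t_1$, \eqref{qone} gives $|q_1|\le\kappa+Chq_2\le\frac32q_2$. So $\Im e>0.55$, and $\dot Z\ge h$ by \eqref{lead}. By continuity this persists up to time $1$, and
\[
q_2(t)\ge\kappa+\tfrac14h^2(t-t_1)^2 .
\]
On $[t_1,1]$ we have $0\le1-\Im e\le|q_1|/q_2\le Ch+\kappa/q_2$, and the integral of $\kappa/q_2$ is $O_K(\sqrt\kappa)$. Integrating \eqref{lead} and using \eqref{rough}, we obtain
\[
Z=2ht\,(1+O(\ep))+O_K(t_1+\sqrt\kappa),\qquad
\omega=\tfrac i2h^2t^2(1+O(\ep))+O_K(t_1+\sqrt\kappa).
\]
Hence $\Phi=2\ep^5\omega c=\alpha t^2(1+O(\ep))+O_K(t_1+\sqrt\kappa)$.
\end{proof}

It follows that \eqref{reduced} has a solution on $[0,1]$ for every $p$ and every input with $\|F\|_{L^\infty}\le\frac12$.

\subsection{Balancing and tipping}
Take $F=0$, and let $P^\pm$ be the set of $p\in[-1,1]$ for which $\pm q_2>\kappa$ at some time in $[0,1]$. These sets are relatively open. By Lemma \ref{escape} they are disjoint, and $\pm1\in P^\pm$. So some $p_0=p_0(\kappa)$ belongs to neither. We call the corresponding solution \emph{balanced} and mark it by a superscript $0$; thus $|q_2^0|\le\kappa$ on $[0,1]$. This choice is what allows $w$ to be arbitrary.

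\begin{lemma}\label{tip}
Let $p=p_0$ and $F\in\F(\pm\beta)$. If $\kappa\le1/K$, then $|q_2|$ first reaches $\kappa$ at a time $t_1\le K\kappa^{1/5}$, and $q_2(t_1)=\pm\kappa$.
\end{lemma}

\begin{proof}
We work on the largest interval $[0,t_1]$ in whose interior $|q_2|<\kappa$. For any quantity $f$ write $[f]=f-f^0$. Put
\[
\xi=\frac{[q_1]}\kappa,\qquad \eta=\frac{[q_2]}\kappa,\qquad \eta^*(t)=\sup_{[0,t]}|\eta|,\qquad I(t)=\frac{t^4}4+\int_0^t\eta^* ,
\]
and let $H(t)=\sup_{[0,t]}(|[a]|+|[b]|+|[c]|)$. Since $|[\Phi]|\le KH$, \eqref{lip} gives
\begin{equation}\label{dz}
[z]=-i\int_0^tF+O_K\Big(t^4+\int_0^tH\Big).
\end{equation}
Both $q/\kappa$ and $q^0/\kappa$ lie in $[\frac12,\frac32]\times[-1,1]$. On this rectangle $q/|q|$ is smooth, and its imaginary part has a positive derivative in the second variable. Hence
\begin{equation}\label{de}
|[e]|\le C(|\xi|+|\eta|),\qquad \Im[e]=\vartheta_0\eta+O(|\xi|),\qquad C^{-1}\le\vartheta_0(t)\le C .
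\end{equation}
Let $S=H+|\xi|+|\eta|+t^3$. By \eqref{reduced}, the derivatives of $[a]$, $[b]$, $[c]$ and $[\tau]$ are $O_K(S)$. By \eqref{qone},
\[
\xi=-\tau\eta-[\tau]\frac{q_2^0}\kappa+\int_0^t\Big(\dot\tau\eta+[\dot\tau]\frac{q^0_2}\kappa\Big).
\]
So $H\le K\int_0^tS$ and $|\xi|\le Kt\eta^*+K\int_0^tS$. Gronwall's inequality gives $\int_0^tS\le KI$. Since $I\le t(\eta^*+t^3)$, we conclude that
\begin{equation}\label{slave}
H\le KI,\qquad H+|\xi|\le Kt(\eta^*+t^3).
\end{equation}

Because $\beta=|\beta|c_0$ and $c\mu=c_0(1+O(h))$, the number $\pm\Re\big(c\mu\int_0^t\bar F\big)$ lies between $|\beta|t^3/6$ and $|\beta|t^3$. Also $(1-|q|)\bar s=1+O(t+\kappa)$ and $|Z^0|\le Cht$. We take differences in \eqref{dome} and use \eqref{dz}--\eqref{slave}. This gives
\begin{align}
[\dot Z]&=\vartheta_1\eta\pm\vartheta_2t^3+O_K\big((t+\kappa)(\eta^*+t^3)\big),\label{one}\\
\kappa\dot\eta&=h(\Re s)\,[Z]+O_K(tI),\label{two}
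\end{align}
where $K^{-1}\le\vartheta_1(t),\vartheta_2(t)\le K$.

Take the upper sign; for the lower one replace $(\eta,[Z])$ by $(-\eta,-[Z])$. For fixed $\kappa$, the inequality $\kappa\eta^*\le CH\le KI$ and Gronwall's inequality show that $\eta^*(t)/t^4$ is bounded as $t\to0$. By \eqref{one} and \eqref{two}, $\dot\eta>0$ for all sufficiently small $t>0$.

Choose $t_0>0$ small in terms of the constants in \eqref{one} and \eqref{two}, and assume $\kappa\le t_0$. Suppose that $\eta$ is increasing on $[0,t]$, where $t\le\min(t_0,t_1)$. Then $\eta^*=\eta$ there, so \eqref{one} gives $[\dot Z]\ge\dot I/K$ and $[Z]\ge I/K$. Now \eqref{two} gives $\kappa\dot\eta\ge I/K>0$ at time $t$. By continuity, $\eta$ is increasing on all of $[0,\min(t_0,t_1)]$, and $\kappa\eta\ge t^5/K$ there. But $\eta\le2$. So for small $\kappa$ we have $t_1\le K\kappa^{1/5}<t_0$. Finally $q_2(t_1)>q_2^0(t_1)\ge-\kappa$, which forces $q_2(t_1)=\kappa$.
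\end{proof}

\begin{proof}[Proof of Proposition \ref{switch}]
In case (i), Lemma \ref{tip} lets us apply Lemma \ref{escape} with $t_1\le K\kappa^{1/5}$. In case (ii), Lemma \ref{escape} applies with $t_1=0$. We fix $\kappa$ so small that the output of \eqref{reduced} is within $\delta/2$ of $\F(\pm\alpha)$ in both cases. Since the sets $\F(\pm\beta)$ are weak-$*$ compact, Lemma \ref{locking} shows that the conclusion holds for all large $\lambda$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec.proof}

Let $w_1$ be any trigonometric polynomial, let $R=\|w_1\|_{L^2}+2$, and let $0<\ep_1\le\ep_0(R)$. It suffices to construct a datum $u_0$ as in the theorem with $\|u_0-w_1\|_{L^2}\le8\ep_1$.

Put $\alpha_1=\ep_1^9$. We construct trigonometric polynomials $w_j$, numbers $\alpha_j$ with $|\alpha_j|=\ep_j^9$, times $t_j\in(0,1/j]$ and numbers $\varrho_j>0$. They will satisfy $\ep_{j+1}\le\ep_j/2$, $\|w_{j+1}-w_j\|_{L^2}\le4\ep_j$, and
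\begin{equation}\label{sep}
|z(w_j,F^+)(t_i)-z(w_j,F^-)(t_i)|>\varrho_i\qquad\text{for all }i\le j,\ F^\pm\in\F(\pm\alpha_j).
\end{equation}
In particular $\|w_j\|_{L^2}+1\le R$ for all $j$.

Suppose that $w_j$ and $\alpha_j$ have been chosen, and that \eqref{sep} holds for $i<j$. The function $G=\int_0^t(F^+-F^-)$ satisfies $\frac12|\alpha_j|t^3\le|G|\le|\alpha_j|t^3$. So by \eqref{lip}, \eqref{sep} also holds for $i=j$ if we take $t_j$ small and $\varrho_j=\frac14|\alpha_j|t_j^3$.

By compactness of $\F(\pm\alpha_j)$, the inequalities \eqref{sep} hold with a uniform margin. By \eqref{lip} there is then $\delta>0$ such that they survive when each force is moved by at most $2\delta$ within $\mathcal B$, and each mean is moved by at most $\delta$. Choose $\ep_{j+1}\le\ep_j/2$ with $\ep_{j+1}^9\le\delta/2$. Let $\alpha_{j+1}$ be the positive multiple of $-i\alpha_j$ of modulus $\ep_{j+1}^9$.

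Apply Proposition \ref{switch} to $w_j$, $\ep_j$, $\alpha_j$, $\beta=\alpha_{j+1}$ and $\delta$. Then apply Proposition \ref{realize} with the resulting $\lambda$, and set
\[
w^p_{j+1}=w_j+\mathcal EA'_p\quad(-1\le p\le1),\qquad w_{j+1}=w_{j+1}^{p_0}.
\]
By \eqref{ltwo} at $t=0$, we have $\|w^p_{j+1}-w_j\|_{L^2}\le4\ep_j$. In both cases of Proposition \ref{switch} we have $|F|\le\delta$, so $F+\Phi$ is within $2\delta$ of $\F(\pm\alpha_j)$. We now use \eqref{mean}. Case (i) gives \eqref{sep} for $w_{j+1}$, $\alpha_{j+1}$ and $i\le j$, which closes the induction. Case (ii) gives
\begin{equation}\label{ends}
|z(w_{j+1}^{1},0)(t_i)-z(w_{j+1}^{-1},0)(t_i)|>\varrho_i\qquad(i\le j).
\end{equation}

The sequence $w_j$ converges in $L^2$ to some $u_0$ with $\|u_0-w_1\|_{L^2}\le8\ep_1$, and $w_j^p\to u_0$ uniformly in $p$.

We claim that every sequence $U(w_J^{p_J},0)$ is precompact in $C([0,1];L^2)$. Let $j<J$, and apply \eqref{ltwo} at the stages $J-1,J-2,\dots,j$ in turn. By \eqref{apriori} the force grows by at most $\ep_k$ at stage $k$, so it never exceeds $2\ep_1\le\frac12$. Thus $U(w_J^{p_J},0)$ is within $8\ep_j$ of the set $\{U(w_j,F):F\in\mathcal B\}$, which is compact by Lemma \ref{basic}. As $j$ is arbitrary, the sequence is totally bounded.

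Given $T$, choose $i$ with $t_i\le T$. Pass to a subsequence of $J>i$ along which $z(w_J^{-1},0)(t_i)$ converges, say to $z_*$. The function $p\mapsto z(w_J^p,0)(t_i)$ is continuous. So by \eqref{ends}, for each $\varrho\in(0,\varrho_i)$ there is $p_J$ with
\[
|z(w_J^{p_J},0)(t_i)-z(w_J^{-1},0)(t_i)|=\varrho .
\]
By the claim, a subsequence of the smooth solutions $\exp(-2it\|w_J^{p_J}\|_{L^2}^2)\,U(w_J^{p_J},0)$ converges in $C([0,1];L^2)$. Its limit $u^\varrho$ is a limit solution with $u^\varrho(0)=u_0$, and
\[
\Big|e^{2it_i\|u_0\|_{L^2}^2}\int u^\varrho(t_i,x)\,dx-z_*\Big|=\varrho .
\]
Different values of $\varrho$ therefore give different means at time $t_i$. A continuous extension of the solution map to a neighborhood of $u_0$ would make all these means equal. This proves Theorem \ref{main}.\qed

\appendix

\section{Approximable Lattices}\label{app}

We check the assertions about \eqref{approx} made in the introduction. A lattice is \emph{rational} if its Gram matrix is a multiple of a rational matrix. We use the following forms of Khintchine's theorem, the second of which follows from \cite{Su}. For almost every $y\in\mathbb R$ and almost every $\tau\in\C$,
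\begin{equation}\label{khin}
\liminf_{n\in\mathbb N,\ n\to\infty}n\operatorname{dist}(ny,\Z)=0,\qquad
\liminf_{Q\in\Z[i],\ |Q|\to\infty}|Q|\operatorname{dist}(Q\tau,\Z[i])=0 .
\end{equation}

\begin{proposition}
The following lattices, and all lattices similar to them, are approximable:
\begin{enumerate}
\item every rational lattice;
\item $\omega_1\Z+i\omega_2\Z$, if $y=\sqrt D\,\omega_1/\omega_2$ satisfies \eqref{khin} for some integer $D\ge1$;
\item $\Z+\tau\Z$, if $\Im\tau>0$ and $\tau$ satisfies \eqref{khin}.
\end{enumerate}
\end{proposition}

\begin{proof}
Condition \eqref{approx} is invariant under similarities.

(1) There are nonzero orthogonal vectors $v,v'\in\Gamma$, and $|v'|^2/|v|^2$ is rational. After replacing $v'$ by an integer multiple, $v'=i\sqrt D\,v$ with $D\in\mathbb N$. Take $v_l=lv$ and $v_l'=lv'$.

(2) Take $v=\omega_1n$ and $v'=i\omega_2n'$, where $n'$ is an integer nearest to $ny$.

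(3) Choose $P,Q\in\Z[i]$ with $|Q|\to\infty$ and $|Q||P+Q\tau|\to0$. Write $P=n_1'-in_1$ and $Q=n_2'-in_2$, and put $v=n_1+n_2\tau$, $v'=n_1'+n_2'\tau$. Then $v'-iv=P+Q\tau\to0$ and $|v|+|v'|\asymp|Q|$. So \eqref{approx} holds with $D=1$.
\end{proof}

Since these conditions hold almost everywhere, Theorem \ref{main} applies to almost all of the tori in any full-measure Diophantine class, such as the generic tori of \cite{DGG}.

\end{document}
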